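# Agreement in Linear Time with Linearly Many Messages, for Any Number of Crashes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deterministic consensus among $n$ synchronous processes, up to $t$ of which may crash, requires $\Omega(t)$ rounds and $\Omega(n)$ messages. Each bound is known to be attainable separately, but the two have been attained together only for $t=O(n/\log n)$. We give a protocol that attains both for every $t<n$. It solves interactive consistency, and hence also consensus, checkpointing and gossip. For binary consensus we further reduce the communication to $O(n)$ bits, still in linear time, whenever a fixed fraction of the processes survives.

## 1 Introduction

### 1.1 Silence and the Cost of Agreement

Processes that must coordinate pay in time and in messages, and in a synchronous system the one can be traded for the other. Lamport [19] observed that a message that fails to arrive on time carries information. Ben-Zvi [4], and Ben-Zvi and Moses [5], built a theory of causality for failure-free systems on this observation. There, information travels along chains of real and *null* messages, and *bound guarantees* let a process rely on deliveries that nobody has acknowledged.

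We settle a question about systems with failures, where silence also carries information. Galil, Mayer and Yung [14] showed in 1995 that $O(n)$ messages suffice for consensus under crashes, but their protocol takes superlinear time. It has remained open whether the optimal number of messages is compatible with optimal time.

A process that may crash cannot guarantee anything, so its silence says little. A group can offer more: it can promise that a message will arrive by a deadline unless *all* of its members crash. Silence at the deadline then proves that the whole group is gone. Our task is to issue such guarantees at a constant cost per process.

### 1.2 The Synchronous Model with Crashes

Processes $1,\dots,n$ form a complete network and run in lock-step rounds. The numbers $n$ and $t<n$ are known to all. In each round a process sends messages to any set of processes, receives the messages sent to it in that round along with their senders' names, and updates its state.

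At most $t$ processes crash. A crashing process sends an arbitrary subset of its messages for that round, and does nothing afterwards. We count all messages, including those sent by or to faulty processes. All protocols are deterministic, and all bounds are worst-case.

**Definition 1 (Interactive consistency).** Every process has an input. Every process that does not crash must decide on a partial map from processes to their inputs. All decisions must be equal. The map must have an entry for every process that decides, and none for a process that crashed before sending any message.

In *consensus*, the processes must all decide on the same one of their inputs. Taking the first entry of the map solves it. Taking the domain of the map solves *checkpointing*, and *gossip* is Definition 1 without the requirement of equality.

### 1.3 Time, Messages, Agreement

**Theorem 1 (Linear Agreement Theorem).** *For all $t<n$, interactive consistency can be solved in $O(t+1)$ rounds with $O(n)$ messages. The implied constants are absolute.*

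**Theorem 2 (Linear Bits Theorem).** *Fix $\rho>0$. For all $t\le(1-\rho)n$, binary consensus can be solved in $O(t+1)$ rounds with $O(n)$ one-bit messages. The implied constants depend only on $\rho$.*

Consensus requires $\min(t+1,n-1)$ rounds [12] and $\Omega(n)$ messages [2], so both theorems are optimal up to constant factors. Theorem 1 places no bound on the length of a message. Both protocols use fixed tables whose existence we prove by the probabilistic method. Every process can find the same tables by exhaustive search, since local computation is not charged.

### 1.4 Road Map

Section 2 introduces *polls*, the group guarantees on which Theorem 1 rests. Section 3 develops the *delegation tree*, which works as long as a constant fraction of the processes survives. Section 4 uses the tree to prove Theorem 2 and to conduct polls with many survivors. Section 5 handles polls with few survivors and proves Theorem 1.

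### 1.5 Related Work

The protocol of Galil, Mayer and Yung [14] sends $O(n)$ messages in $O(n^{1+\epsilon})$ rounds. They also achieve $O(n)$ bits for binary consensus, in exponential time. Among linear-time protocols, Chlebus and Kowalski [8] send $O(n\log^2t)$ messages when $n-t=\Omega(n)$, and Chlebus, Kowalski and Strojnowski [10] send $O(n\log^4n)$ bits for every $t<n$.

The closest work is that of Chlebus, Kowalski and Olkowski [9], who seek linear time and linear communication for $t$ as near to $n$ as possible. They solve binary consensus with $O(n+t\log t)$ bits for $t<n/5$, and checkpointing with $O(n+t\log n\log t)$ messages. These costs are linear for $t=O(n/\log n)$ and $t=O(n/\log^2n)$ respectively. With randomization, Gilbert and Kowalski [15] achieve $O(n)$ messages with high probability when a minority crashes.

Several of our tools have earlier sources. Silence under crashes is analyzed by Goren and Moses [16] and by Nataf, Goren and Moses [20]. Taking over at staggered deadlines appears in Dwork, Halpern and Waarts [11]. Agreement on expanders goes back to Dwork et al. [13], and [9] follows it by a separate step that spreads the decision, as we do. Probabilistically chosen committees are used by Bracha [7], trees of committees by King et al. [18], and recursion on subcommittees by Berman, Garay and Perry [6]. Fixed random orders are used by Anderson and Woll [3]. Announcing a value before committing to it is familiar from Skeen [21]. Our deadline guarantees resemble the bound guarantees of [4, 5].

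## 2 Studying Agreement via Polls

**Example 1.** The $n$ players of an orchestra must settle whether tonight's concert goes ahead. Any of them may lose phone service for good at any moment. They adopt a rule: player $j$ accepts the verdict of whoever calls in round $j$, and makes up his own mind if nobody calls.

If every earlier player calls player $j$, the rule is safe, because silence proves that all of them are cut off. This takes about $n^2/2$ calls. If only player $j-1$ calls, then $n-1$ calls are made, but silence says nothing about the players before $j-1$. □

We want the meaning of the first kind of silence at the price of the second.

**Definition 2 (Request).** A *request* consists of an addressee and a content. A process *executes* it by sending the content in one round and noting the *result* in the next. The result is the addressee's reply, or the fact that none came. A request may be executed repeatedly, and a live addressee that has a reply gives it every time.

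**Definition 3 (Poll).** A *poll* is specified by a list $L$ of processes, a set $U$ of requests and a starting round. Some members of $L$, the *participants*, know these data and hold an input each. The other members take no part. The poll lasts a fixed number of rounds, and the participants alive at its end are its *finishers*. All finishers must output the same *report*, which contains

- **(P1)** the inputs, as supplied by their owners, of a set of participants that includes every finisher, and
- **(P2)** for each request in $U$, the result of an execution of it during the poll.

Property (P2) immediately gives the guarantee we are after.

**Lemma 1.** *Let $p$ be the addressee of a request in $U$, and let $p$ be alive at the end of the poll. If the poll has a finisher, then $p$ has received the request, and its reply, if it has one, is in the report. Thus, if $p$ has received nothing, all participants have crashed.*

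**Theorem 3 (Poll Theorem).** *There is an integer $C$ such that, whenever $|U|\le|L|=k$, a poll can be conducted in exactly $Ck$ rounds with at most $Ck$ messages, requests and replies included. This holds for every set of participants and any number of crashes.*

The proof is completed in Section 5. Except in the proof of Theorem 2, messages carry labels naming the part of the protocol to which they belong.

## 3 Delegation Trees

### 3.1 Introduction

A committee can save messages by handing its work to a smaller committee and waiting. If the deadline passes in silence, it tries another. Trying the candidates one at a time is too slow, and trying them all at once is too expensive. We therefore try $w$ at a time, up to $w$ times, each candidate being $6w$ times smaller than its parent. Any $w$ candidates together are smaller than the parent, which controls both time and messages. All $w^2$ together are much larger than the parent, which makes it costly to disable them all.

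In Sections 3 and 4 we fix a list $L$ of $k$ processes and a constant $0<\rho\le1/2$. Implied constants depend only on $\rho$. Put

$$\theta=\frac{\rho}{100},\qquad w=\Big\lceil\frac{150}{\rho^2}\Big\rceil,\qquad \varepsilon=\frac{\theta}{w^2},$$

$$K_0=\frac{2}{\rho^2},\qquad K_1=(3w^2+2)K_0,\qquad K_2=2+12wK_0,\qquad s_*=8wK_1 .$$

### 3.2 Committees and Links

Let $s_j=\lfloor k/(6w)^j\rfloor$. Let $D$ be the largest $j$ with $s_j\ge s_*$, or $0$ if there is none.

**Definition 4 (Delegation tree).** The *delegation tree* has depth $D$. A node of depth less than $D$ has $3w^2$ children, arranged in three *stages*, each made of $w$ *batches* of $w$ children. A node of depth $j$ has *size* $s_j$. It has *seats* $1,\dots,s_j$, occupied by distinct members of $L$, who form its *committee*. The committee of the root is $L$.

Leaves have size $O(1)$. Throughout, $s$ is the size of a node and $s'$ the size of its children. We have

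$$\frac{s}{12w}\le s'\le\frac{s}{6w},\qquad \varepsilon s\le\theta s'. \tag{1}$$

Given $A\subseteq L$, call a node *bad* if fewer than $\rho s/2=50\theta s$ of its seats are occupied by members of $A$. A *subtree* is a set of nodes that contains the root and is closed under taking parents.

**Lemma 2.** *The committees can be chosen so that, for every $A\subseteq L$ with $|A|\ge\rho k$ and every subtree $Y$, the bad nodes of $Y$ have total size at most $K_0k+K_1|Y|$.*

**Proof.** The root is never bad. Choose the other committees independently and uniformly. By Hoeffding's inequality [17], the mean of $s$ bits sampled without replacement falls at least $\eta$ below the population mean with probability at most $e^{-2\eta^2s}$. So, for fixed $A$, a node is bad with probability at most $e^{-s/K_0}$.

A subtree with $N$ nodes is determined by listing, in depth-first order, which children of each node it contains. Hence there are at most $2^{(3w^2+1)N}$ ways to choose such a subtree and a subset of its nodes. If the subset has total size above $K_0k+K_1N$, then all its nodes are bad with probability at most $e^{-k-(3w^2+2)N}$. Summing over these choices and the at most $2^k$ sets $A$, the lemma fails with probability at most $\sum_{N\ge1}e^{-N}<1$. ■

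Fix such committees. To connect them we use expanders. For every $\lambda>0$ there is a $\Delta$ such that, for every $s$, some $\Delta$-regular multigraph $\Gamma_s$ on $\{1,\dots,s\}$ has all nontrivial normalized eigenvalues at most $\lambda$ in absolute value. (Take the 4-regular expanders of [1] for large $s$, take connected non-bipartite 4-regular multigraphs for the remaining $s$, and raise them all to a fixed power.) We use $\lambda=\varepsilon^{3/2}$.

Let $d(v,X)$ be the fraction of the edges at $v$ that lead into $X$. The eigenvalue bound gives $\sum_v(d(v,X)-|X|/s)^2\le\varepsilon^3|X|$. Therefore:

- **(E1)** At most $\varepsilon|X|$ vertices $v$ satisfy $\big|d(v,X)-|X|/s\big|\ge\varepsilon$.
- **(E2)** If $|X|\ge\varepsilon s$, then at most $\varepsilon s$ vertices have no neighbor in $X$.

Seat $u$ of a node of size $s$ is *linked* to seat $v$ of each of its children if $u$ and $v$ are adjacent in $\Gamma_s$.

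### 3.3 Programs on the Tree

A *program* gives each node a fixed schedule. The schedule consists of local steps and up to three of the node's stages. Only *active* seats follow it. The active seats of the root are given, and other seats are activated from above. An active seat may *drop out*. If it completes the schedule, it produces an *output*.

**Definition 5 (Running a stage).** A seat enters a stage with a *payload*, and is initially *unanswered*. The batches are handled in order, each in three steps. Let $\kappa=2$ for the first batch and $\kappa=4$ for the others.

1. Every seat that entered the stage sends its payload over its links to the children in the batch. It adds a *flag* if it is still unanswered. Seat $v$ of a child becomes active if $d(v,X_v)\ge\kappa\theta$, where $X_v$ is the set of seats from which it received a flag. Its input is the set of pairs (seat, payload) that it received.
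2. The children in the batch run their schedules in parallel.
3. Every seat of these children that has an output sends it back over its links. An unanswered seat that receives any outputs takes one of them as its *answer*.

Seats that are still unanswered after the last batch drop out.

A member of $L$ may stop at any time, by crashing or otherwise, or may never start. It is *steady* if it takes part from the beginning of the program to the end. A seat is steady if its occupant is.

**Definition 6 (Tame program).** A program is *tame* if the following hold at each node, in every run.

1. The local steps take $O(s)$ rounds.
2. Apart from remaining unanswered, a seat drops out only by failing a *test* in the schedule.
3. No seat fails a test that at least $2\theta s$ steady seats reach.

**Theorem 4 (Delegation Theorem).** *A tame program lasts $O(k)$ rounds. In every run with at least $\rho k$ steady processes:*

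1. *at most $2K_2k$ seats become active in the whole tree;*
2. *if at least $20\theta k$ steady seats of the root are active, then all but at most $15\theta k$ of them produce outputs.*

### 3.4 Retries Require Failures

Fix such a run, and let $A$ be its set of steady processes. Working up from the leaves, call a node *blocked* if it is bad, or if all $w^2$ children in one of the stages it uses are blocked.

Let $Y$ be the smallest subtree with the following property. For every stage used by a node of $Y$, the first batch lies in $Y$; and if all nodes of that batch are blocked, the whole stage lies in $Y$.

**Lemma 3.** *The nodes of $Y$ have total size at most $K_2k$, and the root is not blocked.*

**Proof.** This is clear if $D=0$, so assume that all nodes have size at least $s_*$. Let $M$, $P$ and $Q$ be the total sizes of all nodes, the bad nodes and the blocked nodes of $Y$.

A blocked node of $Y$ that is not bad has a wholly blocked stage. That stage lies in $Y$, and by (1) its total size is at least $ws/12\ge2s$. Hence $Q-P\le Q/2$, that is, $Q\le2P$.

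The first batches of a node have total size at most $3ws'\le s/2$, and a stage is $w$ times as large as its first batch. Hence $M\le k+M/2+wQ$, which gives $M\le2k+4wP$.

Since $|Y|\le M/s_*$, Lemma 2 yields

$$P\le K_0k+\frac{M}{8w}\le K_0k+\frac{k}{4w}+\frac P2 .$$

So $P\le3K_0k$, $Q\le6K_0k$ and $M\le K_2k$. The root is not bad. If it were blocked, we would have $Q\ge wk/12>6K_0k$. ■

**Lemma 4.** *Consider a batch of a node of size $s$.*

(a) *If the set $X$ of seats that send any flag has $|X|\le(\kappa-1)\theta s$, then each child in the batch has at most $\varepsilon|X|$ active seats.*

(b) *If at least $(\kappa+1)\theta s$ seats send flags over all their links, then in each child in the batch all but at most $\theta s'$ steady seats become active.*

**Proof.** In (a), an active seat $v$ has $d(v,X)\ge|X|/s+\theta$. In (b), let $X$ be the set of seats mentioned. A steady seat $v$ that is not active has $d(v,X)<|X|/s-\theta$. Both claims follow from (E1) and (1), because $\theta\ge\varepsilon$. ■

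**Lemma 5.** *Let $x$ be a node of size $s$.*

(a) *Suppose that a batch of $x$ contains an unblocked child and satisfies the hypothesis of Lemma 4(b). Then at most $\varepsilon s$ seats complete that batch unanswered.*

(b) *If $x$ is not blocked and has at least $20\theta s$ active steady seats, then all but at most $15\theta s$ of them produce outputs.*

**Proof.** We use induction from the leaves.

(a) The unblocked child is not bad, so by Lemma 4(b) it has at least $49\theta s'$ active steady seats. By (b) for the child, at least $34\theta s'\ge\varepsilon s$ of them produce outputs and send them back. By (E2), all but $\varepsilon s$ seats of $x$ are linked to one of these.

(b) Suppose that some stage leaves more than $5\theta s$ steady seats unanswered. These seats sent flags over all their links in every batch. Since $x$ is not blocked, some batch contains an unblocked child, and (a) is contradicted. So the stages remove at most $15\theta s$ steady seats. Taking the tests in order, each is reached by at least $5\theta s$ steady seats, and so removes none. ■

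**Proof of Theorem 4.** Let $T_j$ be the longest duration of a schedule at depth $j$. Then $T_j\le O(s_j)+3w(T_{j+1}+2)$. Since $3ws_{j+1}\le s_j/2$, induction gives $T_j=O(s_j)$. Claim 2 follows from Lemmas 3 and 5(b).

For claim 1, let $\alpha(x)$ be the number of active seats of $x$. We show, from the root down, that every node $y\notin Y$ with parent $x$ satisfies

$$\alpha(y)\le\varepsilon\,\alpha(x). \tag{2}$$

By (1), this also implies that at most a $\theta$ fraction of the seats of $y$ are active. We may assume that $x$ uses the stage containing $y$.

If $x\notin Y$, then $\alpha(x)\le\theta s$ by induction, and Lemma 4(a) gives (2).

If $x\in Y$, then $y$ lies in a later batch of a stage whose first batch contains an unblocked child. Let $X$ be the set of seats that send a flag to the batch of $y$. All of them sent flags over all their links in the first batch, and completed it unanswered. If $|X|\ge3\theta s$, Lemma 5(a) would give $|X|\le\varepsilon s$, which is absurd. So $|X|<3\theta s$, and Lemma 4(a) with $\kappa=4$ gives (2).

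The total number $N$ of active seats therefore satisfies $N\le K_2k+3w^2\varepsilon N\le K_2k+N/2$. □

## 4 Agreement When Many Survive

### 4.1 Flooding

Suppose that some seats of a node hold values from an ordered set. *Flooding* takes $s$ rounds and involves only these seats. In each round, a seat sends its current value to its neighbors in $\Gamma_s$, unless it has sent that value before. It then keeps the least value it has seen. With $c$ distinct initial values, a seat sends at most $c\Delta$ messages.

**Lemma 6.** *If at least $3\varepsilon s$ seats complete the flooding, then all but at most $\varepsilon s$ of them end with the same value.*

**Proof.** A value that a seat first acquires in round $i$ has passed through $i+1$ distinct seats, so $i\le s-1$. Every seat that completes the flooding has therefore sent its final value to all its neighbors. So two adjacent seats that both complete it agree.

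Divide these seats into classes by final value. If some class has at least $\varepsilon s$ members, (E2) gives the claim. Otherwise, some union of classes has size in $[\varepsilon s,2\varepsilon s)$. More than $\varepsilon s$ seats then have no neighbor in this union, contrary to (E2). ■

### 4.2 Sufficiency of Single Bits

After flooding, a process cannot tell whether it holds the prevailing value. The delegation tree provides the test.

**Proof of Theorem 2.** We may assume $\rho\le1/2$. Let $L$ consist of the first $k=\min(n,2t+1)$ processes. At least $\rho k$ of them never crash.

If $k<(s_*+1)^3$, the members of $L$ flood their inputs over the complete graph for $k$ rounds and send the common result to everyone. This takes $O(1)$ rounds and $O(n)$ bits.

Otherwise, let $D'$ be the largest integer with $w^{2D'}\le k$. Since $6w\le w^{4/3}$, we have $s_{D'}\ge\lfloor k^{1/3}\rfloor\ge s_*$, so $D'\le D$. Define a tame program **Echo**, with empty payloads and outputs and no tests. A node of depth less than $D'$ runs one stage. At depth $D'$, active seats produce outputs at once.

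Only flags and outputs need to be sent, and each is a single bit. We carry out each of the three steps of Definition 5 one child at a time. This does not affect Lemma 4 or claims 1 and 2 of Theorem 4, whose proofs use only the order of the steps. Each round now serves a single parent and child, so the round and the sender determine the meaning of a bit. Echo uses at most $2w^{2D'}\le2k$ nodes, and hence $O(k)$ rounds.

The protocol is as follows.

1. The members of $L$ flood their inputs on $\Gamma_k$.
2. For $z=0,1$ in turn, Echo is run with the holders of $z$ active at the root. A process that produces an output at the root becomes a *witness* for $z$.
3. Every process $p$ queries the members of $L$ in a fixed order $\pi_p$, one every two rounds. Witnesses reply with their value. Process $p$ decides on the first reply and stops querying.

By Lemma 6, all but $\varepsilon k$ of the processes that complete step 1 hold the same input value $z^*$. In the Echo for the other value, Lemma 4(a) and (1) show inductively that a node of depth $j$ has at most $\varepsilon^{j+1}k\le\theta s_j$ active seats. Since $\varepsilon^{D'+1}k<1$, no seat at depth $D'$ is active, and so no seat produces an output. All witnesses are therefore witnesses for $z^*$. By Theorem 4, at least $\rho k-\varepsilon k-15\theta k\ge\rho k/2$ of them never crash. So every surviving process decides, and all decisions are $z^*$.

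The protocol takes $O(k)=O(t+1)$ rounds, and steps 1 and 2 send $O(k)$ bits. For step 3, choose the orders independently at random, and fix $W\subseteq L$ with $|W|\ge\rho k/2$. Let each process query until it hits $W$. Each query hits with conditional probability at least $\rho/2$. The total number of queries thus exceeds $N=\lceil16n/\rho\rceil$ with probability at most $\Pr[\mathrm{Bin}(N,\rho/2)<n]$. This binomial has mean $\mu\ge8n$, so Chernoff's bound makes the probability at most $e^{-\mu/8}\le e^{-n}$. There are at most $2^n$ sets $W$, so one choice of orders serves them all. With this choice, step 3 sends at most $2N$ bits. □

### 4.3 Agreeing and Finishing

Polls call for agreement on arbitrary data, and for every request to be executed. We give a program for each purpose.

**Agree.** Every active seat has an input. At a leaf, the active seats spend $s$ rounds sending one another all the pairs (seat, input) that they know. Each then tests that it knows at least $\theta s$ pairs, and outputs them.

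At any other node, to *collect* is to run a stage whose children run Agree. An answer contains inputs of seats of a child. The union of these inputs is a set of pairs (seat, payload) of the present node, which we call the *harvest*. The seat tests that its harvest has at least $\theta s$ pairs. The schedule is:

1. Collect, with the inputs as payloads. A seat's harvest becomes its *candidate*.
2. Flood the candidates, in some fixed ordering.
3. Collect, with the candidates now held as payloads. Output the most frequent candidate in the harvest.

**Lemma 7.** *In every run, all outputs of a node running Agree are equal, and they consist of at least $\theta s$ correct pairs (seat, input). Agree is tame, and each active seat sends $O(1)$ messages.*

**Proof.** At a leaf, a pair first learned in round $i$ has passed through $i+1$ distinct seats, so $i\le s-1$. Hence the seats that complete the exchange know the same pairs. These include the pairs of all active steady seats, which gives the condition on the test.

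At any other node, assume the lemma for the children. There are at most $w^2$ candidates, and each consists of at least $\theta s$ correct pairs. In particular, flooding costs $O(1)$ messages per seat.

If any seat produces an output, then at least $\theta s\ge3\varepsilon s$ seats completed the flooding. By Lemma 6, all but $\varepsilon s$ of them hold the same candidate. That candidate has a strict majority in every harvest that passes the test of step 3.

It remains to check the tests. Any answer contains the inputs of at least $\theta s'\ge\varepsilon s$ seats of a child. By (E2), all but $\varepsilon s$ seats of the node are linked to one of those seats. A steady seat in the stage sends its payload in every batch. So if $2\theta s$ steady seats reach the test, every harvest has at least $2\theta s-\varepsilon s\ge\theta s$ pairs. ■

A *job* is a set of requests, executed together. A *record* lists some jobs, and gives for some of them the results of actual executions. The remaining jobs are *open*.

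**Finish.** All active seats of the node start with the same record, which has at most $s$ open jobs. At a leaf, each active seat executes all open jobs and outputs the completed record. At any other node, the open jobs are numbered $1,2,\dots$, and the schedule is:

1. Seat $v$ executes the jobs whose numbers are adjacent to $v$ in $\Gamma_s$.
2. The seats perform the three steps of Agree, with their results as inputs. They enter the agreed results in the record, preferring the lowest seat when a job was executed by several.
3. They run a third stage with the new record as payload, in which the children run Finish on that record. Each seat outputs its answer.

**Lemma 8.** *In every run, each output of Finish is a record with no open jobs. Finish is tame. Each active seat executes $O(1)$ jobs and sends $O(1)$ other messages.*

**Proof.** By Lemma 7, all seats that enter step 3 hold the same record, and it covers the jobs of at least $\theta s\ge\varepsilon s$ seats. By (E2), at most $\varepsilon s\le s'$ jobs remain open. The children thus start as required, and the first claim follows by induction. The others follow from Lemma 7 and the bounded size of the leaves. ■

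### 4.4 The Fast Track

Theorem 4 bounds the cost only when many processes are steady. A budget removes this restriction.

The *fast track* is run by the participants in $L$, for a set $U$ of requests and an *audience* $V\supseteq L$. Split each of $U$ and $V$ into $k$ parts, as evenly as possible. Four programs are run in succession.

- **F1.** Finish, where job $i$ consists of the $i$th part of $U$ and of requests asking the $i$th part of $V$ for their inputs.
- **F2.** Agree, with the resulting records as inputs. The record of the lowest seat in the output is the *proposal*.
- **F3.** Finish, where job $i$ sends the proposal to the $i$th part of $V$.
- **F4.** Finish, where job $i$ sends the word *commit* to the $i$th part of $V$.

In F1, all participants are active at the root. In each later program, the active seats of the root are those that produced an output in the previous one.

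As soon as a process has become active in more than $8K_2/\rho$ seats in total, it *retires*. It does nothing further in any seat, but still receives and answers requests.

**Lemma 9.** *The fast track lasts $O(k)$ rounds. In every run it executes $O(k)$ jobs and sends $O(k)$ other messages, and:*

(a) *All proposals are equal, and contain a result for every request of F1.*

(b) *If anyone receives commit, then every member of $V$ that is alive at the end has received the proposal.*

(c) *If at least $2\rho k$ participants are alive at the end, then every live member of $V$ has received commit.*

**Proof.** The duration is given by Theorem 4. Each process acts in $O(1)$ seats, so the cost follows from Lemmas 7 and 8. These lemmas also give (a). If commit is sent, then some seat of the root produced an output in F3, and (b) follows from Lemma 8.

For (c), we first show that fewer than $\rho k$ processes retire. Otherwise, let $\tau$ be the first round at whose end at least $\rho k$ have retired. Consider the run of the four programs, without budgets, in which

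- the crashes through round $\tau$ are as in the given run,
- the processes that retired before round $\tau$ stop acting in their seats when they did, and
- nobody else stops.

The two runs have the same activations through round $\tau$, so the new run has more than $\rho k\cdot8K_2/\rho=8K_2k$ of them. But it has at least $\rho k$ steady processes, so Theorem 4 allows only $2K_2k$ in each of the four programs. This is a contradiction.

Thus at least $\rho k=100\theta k$ participants are steady throughout. By Theorem 4, each program loses at most $15\theta k$ of them at the root. Some seat of the root therefore produces an output in F4, and Lemma 8 gives (c). ■

## 5 Agreement When Few Survive

### 5.1 Introduction

If the fast track fails, the survivors are few, and they can afford several polls among themselves. First, however, they must find one another. Silence will let them search one group at a time, without examining the same crashed processes again and again.

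Set

$$m=1000,\qquad\gamma=1/m,\qquad\delta=\gamma^4,\qquad\rho=\delta/2 .$$

Let $c_0$ be an integer such that the fast track, with $V=L$ and $|U|\le k$, takes at most $c_0k$ rounds and $c_0k$ messages. We prove Theorem 3 by induction on $k$, with

$$C=2(c_0+12m+54).$$

The poll begins with the fast track. Let $Z$ be the set of participants that survive it without receiving commit. By Lemma 9(c), $|Z|<\delta k$. If $k\le1/\delta$, then $Z$ is empty, and every finisher outputs the proposal. So assume $k>1/\delta$.

Only the members of $Z$ run the rest of the protocol. They conduct polls on subsets of $Z$, and these are available by induction. The *weight* of a part of the protocol is the total length of the lists of the polls that it starts. Its *direct* messages are those sent outside these polls. A part of weight $W$ thus sends at most $CW$ messages besides its direct ones.

A *group* is a nonempty subset of $Z$ whose live members all know the subset and are at the same point of the protocol.

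### 5.2 Serving and Absorbing

A small group may have to execute many requests.

**Serve$(G,U')$.** Let $G$ be a group of size $g$, let $|U'|=u$, and put $q=\lceil\sqrt{u/g}\,\rceil$. The members keep working copies of $G$ and $U'$. While more requests than members remain, they perform an *epoch*:

1. As many remaining requests as possible are dealt out by a fixed rule, at most $q$ to each member.
2. Each member executes its share.
3. The remaining members hold a poll with no requests, using their results as inputs.
4. The shares of the members in the report are deleted, and so are the members missing from it.

They then hold a final poll, with their own inputs and the remaining requests.

No live member is ever deleted, and all live members hold the same working copies. So the inputs from the final poll, together with the results from all the polls, form a report satisfying (P1) and (P2).

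**Lemma 10.** *If $u\le\ell$ and $g\le a\le\ell$, then Serve has weight at most $6\sqrt{\ell a}$ and sends at most $6\ell$ direct messages. It can be given a duration of at most $12C\sqrt{\ell a}$ rounds, known in advance to $G$.*

**Proof.** We may assume $u>0$. Consider an epoch that is followed by another. Say it has $g_e$ members, of whom $f_e$ are deleted.

If $qg_e$ requests were dealt out, then $d_e=q(g_e-f_e)$ requests are deleted, so $g_e=d_e/q+f_e$. Otherwise all requests were dealt out, and at most $qf_e$ remain. Since another epoch follows, $g_e-f_e<qf_e$.

These epochs thus have total weight at most $u/q+(q+1)g$. The last epoch and the final poll add at most $2g$. The weight is therefore at most $2\sqrt{ug}+4g\le6\sqrt{\ell a}$.

A request that is dealt out is either deleted in that epoch or belongs to a member that is deleted in it. (If the epoch has no finisher, count all its members as deleted.) So there are at most $u+qg\le3\ell$ direct executions, each costing at most two messages.

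An epoch takes $2+Cg_e\le2Cg_e$ rounds. We may therefore pad Serve to $\lfloor2C(2\sqrt{ug}+4g)\rfloor$ rounds. ■

The next operation enlarges a group, with no intermediate outcome.

**Absorb$(G,I)$.** Here $G$ is a group and $I\subseteq L$.

- **A1.** $G$ serves a probe to each member of $I$. Only members of $Z$ reply. Let $R$ be the set of processes whose replies are in the report, and let $H=G\cup R$.
- **A2.** $G$ serves an invitation to each member of $R$. It names $H$, the starting round of A3, and the current point of the protocol.
- **A3.** The live members of $G$ and the processes that received an invitation hold a poll on $H$ with no requests. If the report lists a member of $G$, the finishers *adopt* $H$ as their group. Otherwise they return to their previous state.

The operation *succeeds* if some process adopts $H$, and *fails* otherwise.

**Lemma 11.** *If Absorb fails, all members of $G$ have crashed. If it succeeds, $H$ is a group that contains every live member of $Z\cap I$.*

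*If $|I|\le\ell$ and $|G\cup(Z\cap I)|\le a\le\ell$, then Absorb has weight at most $13\sqrt{\ell a}$, sends at most $12\ell$ direct messages, and takes at most $26C\sqrt{\ell a}$ rounds.*

**Proof.** A member of $G$ that is alive at the end is a finisher of A3. It is listed in the report, and so it adopts $H$.

Conversely, suppose that the report lists a member of $G$. That member finished A1 and A2. By Lemma 1, every live member of $Z\cap I$ is in $R$, and every live member of $R$ was invited. Hence all live members of $H$ are finishers of A3 and adopt $H$.

The bounds follow from Lemma 10, applied twice, and from $|H|\le a\le\sqrt{\ell a}$. ■

### 5.3 Sweeps

Split $L$ into $m$ consecutive *blocks* of length at most $b=\lceil k/m\rceil\le2\gamma k$. The blocks work in parallel for $\sigma b$ rounds, where $\sigma=104C$. Within a block, number the positions $0,1,2,\dots$, and give position $j$ the *deadline* $\sigma j$.

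**Definition 7 (Sweep).** Suppose that the member of $Z$ at position $j$ reaches its deadline without having been in a group. It then forms a group by itself and starts a *sweep*. For $i=0,1,2,\dots$, as long as position $j+2^i$ exists, *step $i$* of the sweep applies Absorb to the current group and the positions of the block in $[j+2^i,\,j+2^{i+1})$.

By Lemma 11 with $\ell=a=2^{i+1}$, step $i$ takes at most $52C\cdot2^i$ rounds. Steps $0$ through $i$ together take fewer than $\sigma2^i$ rounds. This gives the bound guarantee on which the construction depends:

> **(G)** Step $i$ ends before the deadline of position $j+2^i$.

A process that reaches its deadline outside every group can therefore conclude that all members of $Z$ before it in the block have crashed.

**Lemma 12.** *After $\sigma b$ rounds, the live members of $Z$ in each block, if there are any, belong to a single group. The sweeps of all blocks together have weight at most $91\gamma k$ and send at most $48k$ direct messages.*

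**Proof.** Consider the first sweep in a block, starting at position $j$. All earlier members of $Z$ have crashed, since none of them started a sweep.

By Lemma 11, at the start of step $i$ the group lies in $[j,j+2^i)$ and contains every live member of $Z$ there. By (G), those after $j$ joined before their deadlines, and no later position reaches its deadline during the step. So no other sweep starts in the meantime.

If all steps succeed, the group contains every live member of $Z$ in the block, and no further sweep starts. If step $i$ fails, then all members of $Z$ before position $j+2^i$ have crashed. No live process in the block has been in a group, and no deadline from position $j+2^i$ on has passed. The same argument then applies to the rest of the block. This proves the first claim.

For a sweep from $j$ whose last step is $i$, call the integer interval $J=[j,j+2^{i+1})$ its *span*. Sweeps with no steps cost nothing. By the argument above, the first halves of the spans are disjoint and lie inside their blocks. Summing over all blocks,

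$$\sum_J|J|\le2k .$$

Let $a_J$ be the number of members of $Z$ in the block whose positions lie in $J$. By Lemma 11, the sweep sends at most $24|J|$ direct messages, which gives the total of $48k$. Its weight is at most

$$\sum_{h\le i}13\sqrt{2^{h+1}a_J}\le45\sqrt{|J|\,a_J}.$$

Call $J$ *crowded* if $a_J>\gamma^2|J|$. The sweeps whose spans are not crowded have total weight at most $90\gamma k$.

In each block, choose a minimal subfamily of the crowded spans with the same union. It covers each position at most twice. The unions, over all blocks, therefore have total size at most $2|Z|/\gamma^2\le2\gamma^2k$. The first halves of the crowded spans are disjoint and lie in these unions, so the crowded spans have total length at most $4\gamma^2k$. Since $a_J\le|J|$, their sweeps have total weight at most $180\gamma^2k\le\gamma k$. ■

### 5.4 From Polls to Agreement

**Proof of Theorem 3.** After the fast track, the members of $Z$ go through three phases.

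*Phase 1.* They perform the sweeps.

*Phase 2.* There are $m$ slots of $\lfloor26C\gamma^2k\rfloor$ rounds each. In slot $i$, the group $G$ of block $i$ runs Absorb$(G,L)$, unless an earlier Absorb of this phase has succeeded. Lemma 11 applies with $\ell=k$ and $a=\delta k$, so each operation fits in its slot. After a success, all live members of $Z$ have adopted the same group $H$, and they know to skip the remaining slots. If any member of $Z$ survives the phase, a success occurs no later than the slot of its block.

*Phase 3.* The group $H$ runs Serve$(H,U)$. Each member submits its input, together with the proposal if it received one.

A finisher that received commit outputs the proposal. A finisher in $Z$ outputs the proposal if it appears in the report of Phase 3, and otherwise outputs that report.

If some participant received commit, then by Lemma 9(b) every member of $Z$ holds the proposal, so all finishers output it. If no participant did, then all finishers are in $Z$ and apply the same rule to the same report. The proposal satisfies (P1) and (P2) by Lemma 9(a). The report of Phase 3 is output only when all finishers are in $Z$, and then it satisfies them too.

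Lemmas 10 to 12 give the following upper bounds.

| | Rounds | Weight | Direct messages |
|---|---|---|---|
| Fast track | $c_0k$ | $0$ | $c_0k$ |
| Phase 1 | $208\gamma Ck$ | $91\gamma k$ | $48k$ |
| Phase 2 | $26\gamma Ck$ | $13\gamma k$ | $12mk$ |
| Phase 3 | $12\gamma^2Ck$ | $6\gamma^2k$ | $6k$ |

The rounds add up to at most $c_0k+Ck/2\le Ck$, and we pad the poll to exactly $Ck$ rounds. The weight is below $k/2$, so at most $Ck/2+(c_0+12m+54)k=Ck$ messages are sent. This completes the induction. □

**Proof of Theorem 1.** If $n\le2t$, all $n$ processes hold a poll with no requests and decide on the inputs in its report. By Theorem 3, this takes $Cn\le2Ct$ rounds and at most $Cn$ messages.

If $n>2t$, the first $k=2t+1$ processes run the fast track, with $U=\emptyset$ and all $n$ processes as the audience. More than $k/2\ge2\rho k$ of them survive. By Lemma 9, every process alive at the end has received the same proposal. The proposal contains the input of each such process, and only inputs that their owners supplied. The processes decide on it.

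This takes $O(k)=O(t+1)$ rounds. There are $O(k)$ job executions, each of at most $2n/k$ requests, and $O(k)$ other messages. The total is $O(n)$. □

## 6 Conclusions

Under crash failures, optimal time and optimal message complexity are compatible up to constant factors, however many processes crash. Silence is used in two ways. In the delegation tree, a missed deadline triggers a retry, so a waiting committee needs no progress reports. In a sweep, a missed deadline proves that all earlier groups are gone, so a survivor may take over without consulting anyone.

Some questions remain. Theorem 1 uses long messages, and Theorem 2 needs a constant fraction of survivors. We do not know whether $O(n)$ *bits* suffice in linear time when $t=n-o(n)$. The obstacle in our construction is that groups exchange their membership lists.

Our constants are very large, and the committees and query orders are not explicit. An efficient construction with moderate constants would be of interest. Finally, the running time depends on the bound $t$ rather than on the number of crashes that actually occur, and we leave the message cost of early stopping open.
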